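\documentclass[11pt,a4paper]{amsart}

\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem*{mainthm}{Main Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\parsec}{\subsubsection{}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fk}{\mathfrak{k}}
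\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fw}{\mathfrak{w}}
\newcommand{\lie}[1]{\mathfrak{#1}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\del}{\partial}
\newcommand{\bu}{\bullet}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Vect}{Vect}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\IC}{IC}
\DeclareMathOperator{\Sh}{Sh}

\begin{document}

\title{Twisted eleven-dimensional supergravity from D0-branes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the space of states of the minimal twist of BFSS matrix quantum mechanics for every finite rank $N$.
The sum of these spaces carries an associative product which joins stacks of D0-branes. It is a Hall algebra of points on $\CC^4$, built from coherent cohomology with coefficients in spinors.
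We prove that this algebra is the universal enveloping algebra of the positive Fourier modes of the exceptional super Lie algebra $E(5,10)$ on $\CC^4\times\CC^\times$.
Thus matrix theory reproduces both the Fock space and the cubic couplings of minimally twisted eleven-dimensional supergravity, at every positive momentum and with no large-$N$ limit.
\end{abstract}
\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

Matrix theory is the proposal of Banks, Fischler, Shenker, and Susskind that M-theory is described by the quantum mechanics of D0-branes~\cite{BFSS}.
In its finite-$N$ form~\cite{Sus}, the model of $N\times N$ matrices describes the sector with $N$ units of momentum around a circle.
This requires that $N$ branes bind into exactly one graviton multiplet~\cite{Wit}, and that the bound states join with the couplings of eleven-dimensional supergravity.
Both are questions about a strongly coupled system.

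Twisting turns them into questions of algebra.
Building on Costello and Li's notion of twisted supergravity~\cite{CL}, Raghavendran, Saberi, and Williams constructed an interacting model for the minimal twist of eleven-dimensional supergravity on the product of a Calabi--Yau fivefold with a line~\cite{RSW}.
Its linearized solutions are divergence-free holomorphic vector fields and closed holomorphic two-forms. Its cubic couplings are the structure constants of Kac's exceptional super Lie algebra $E(5,10)$~\cite{Kac}.
On the fivefold $\CC^4\times\CC^\times$ this algebra decomposes into Fourier modes $\fe_n$, and we write
\[
\fe_+=\bigoplus_{n\geq1}\fe_n
\]
for the subalgebra of positive momentum.

The matrix model also has a minimal twist~\cite{ESW,HP}.
Its space of states $\cH_N$ is the cohomology of the supercharge
\[
D=\frac14\sum_{a,b,c,d=1}^4\epsilon_{abcd}\Tr\big(\psi_{ab}[X_c,X_d]\big),
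\]
acting on $GL_N$-invariant polynomial functions of four matrices $X_a$ with values in the spinor module of the fermions $\psi_{ab}$.
Extensions of matrices define a product $\cH_m\otimes\cH_n\to\cH_{m+n}$, which we construct below.
No gravitational field and no fifth complex direction enters these definitions.

\begin{mainthm}
There is an isomorphism of associative superalgebras
\[
U(\fe_+)\xrightarrow{\ \cong\ }\cH=\bigoplus_{N\geq0}\cH_N .
\]
It is $SL_4$-equivariant, it takes momentum to the rank $N$, and it identifies $\fe_N$ with the space of bound states of $N$ branes.
\end{mainthm}

Here a bound state is a class supported where all $N$ branes coincide.
The theorem says that the states of the matrix model form the Fock space of twisted supergravity, and that the commutator of two bound states is the bracket of $E(5,10)$.
This includes the bracket of two odd elements, which comes from the Chern--Simons term of the eleven-dimensional theory.
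The argument has the following steps.
\begin{itemize}
\item In \S\ref{s:modes}, we show that a finite-dimensional symmetry algebra determines each bracket $\fe_m\otimes\fe_n\to\fe_{m+n}$ up to a scalar.
\item In \S\ref{s:matrix}, we construct the product on $\cH$ and show that it has the same symmetries.
\item In \S\ref{s:separate}, we show that bound states form a super Lie algebra whose enveloping algebra embeds in $\cH$.
\item In \S\ref{s:count}, we compute the size of $\cH$ using Hodge modules.
\item In \S\ref{s:proof}, we prove that the scalars are nonzero, and deduce the theorem.
\item Finally, in \S\ref{s:consequences}, we derive the uniqueness of the bound state and the exact character, and we recover all of $E(5,10)$ from $\fe_+$.
\end{itemize}

\subsection*{Relationship to other work on matrix theory}

Hahner and Paquette initiated the study of twisted holography for the BFSS model~\cite{HP}.
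They work in the planar limit and perturbatively around the trivial background, where they find twisted type IIA supergravity. This is the zero mode of the eleven-dimensional theory. Our result concerns the nonzero modes, and is exact at finite $N$.

Indices of D0-branes have been studied extensively; see~\cite{MNS,Nek,KR}. An index determines neither the cohomology nor its product.
In the untwisted model, a proof that there is a unique normalizable ground state appears in the recent preprint~\cite{OAI}, and Herderschee and Maldacena obtained the three-graviton amplitude by a physical argument~\cite{HeM}. We use neither result.

Our theorem is a statement about cohomology at positive momentum. It does not describe higher $A_\infty$ operations, and it does not settle the question, raised in~\cite{RSW}, of quantizing the field theory to all loop orders.

\subsection*{Relationship to Hall algebras}

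The idea that BPS states form an algebra is due to Harvey and Moore~\cite{HaM}, and was made precise for Calabi--Yau threefolds by Kontsevich and Soibelman~\cite{KS}.
Our product uses their correspondence. It pushes forward coherent complexes, as in the categorical Hall algebras of~\cite{Pad}, and its coefficients are the spinors that underlie the fourfold invariants of~\cite{Nek,KR}.
The problem of finding a Hall algebra for $\CC^4$ is posed in~\cite[\S1.2]{RSYZ}.

The closest earlier theorem is Davison's~\cite{Dav2}: the cohomological Hall algebra of $\CC^3$, defined by vanishing cycles, is the enveloping algebra of the positive half of the Poisson algebra of $\CC\times\CC^\times$.
That Poisson algebra belongs to the non-minimal twist of supergravity~\cite{Cos}, \cite[\S4]{RSW}. It is purely even and does not depend on three of the five coordinates.
The outline of our proof is modeled on Davison's, in that we use a Lie algebra of primitive classes, a Heisenberg algebra of derivations, and a Fock representation.
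The new ingredients are a product that treats all four matrices symmetrically, and a microlocal argument that passes from vanishing cycles to coherent cohomology.

\section{Momentum modes of $E(5,10)$}
\label{s:modes}

In this section we describe the supergravity side of the theorem. The main result is Lemma~\ref{lem:unique}.
Indices $a,b,c,d$ run from $1$ to $4$. An index $i$ or $j$ on a coordinate or a matrix runs from $1$ to $3$.

\subsection{Fourier modes}

Give $\CC^4\times\CC^\times$ the coordinates $z_1,\dots,z_4$ and $w=e^{z_5}$, and the volume form $\Omega=\dd z_1\cdots\dd z_5$. Thus $\del_5=w\del_w$.
Let
\[
\fe=\Vect_0(\CC^4\times\CC^\times)\oplus\Pi\Omega^2_{cl}(\CC^4\times\CC^\times)
\]
be the sum of the algebraic divergence-free vector fields and the algebraic closed two-forms.
Vector fields act by Lie derivative, and two-forms are bracketed by the rule $\iota_{[\alpha,\alpha']}\Omega=\alpha\wedge\alpha'$.
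These are the defining formulas of $E(5,10)$.

Let $\fe_n$ be the eigenspace of $\ad\del_5$ with eigenvalue $n$. For $n\neq0$ there is an isomorphism
\begin{equation}\label{eq:modes}
\Vect(\CC^4)\oplus\Pi\Omega^1(\CC^4)\cong\fe_n,\qquad
\xi\mapsto w^n\Big(\xi-\frac{\operatorname{div}\xi}{n}\,\del_5\Big),\quad
\alpha\mapsto\dd(w^n\alpha).
\end{equation}
The de Rham complex is exact in each nonzero mode. So the computation of \cite[\S2]{RSW} identifies $\fe_n$ with the $n$th mode of the linearized BRST cohomology of twisted supergravity, taken with polynomial coefficients and shifted parity. The bracket is induced by the cubic terms of the action. The central extension found there lies in mode zero, and does not affect $\fe_+$.

\subsection{Kinematical symmetries}

\parsec
Let $\fh\subset\fe_0$ be the span of $\del_5$, $\del_a$, $z_a\del_5$, and $\dd z_a\dd z_b$. It is a Heisenberg superalgebra, with nonzero brackets
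\[
[\del_a,z_b\del_5]=\delta_{ab}\,\del_5,\qquad[\dd z_a\dd z_b,\dd z_c\dd z_d]=\epsilon_{abcd}\,\del_5 .
\]
Put $\fk=\lie{sl}_4\ltimes\fh\subset\fe_0$.
A $\fk$-module has \emph{level} $n$ if $\del_5$ acts by $n$, the $\del_a$ are locally nilpotent, and $\lie{sl}_4$ acts locally finitely.

For $n\neq0$, the algebra $U(\fh)/(\del_5-n)$ is the tensor product of a Weyl algebra with a Clifford algebra on six generators.
A module of level $n$ is therefore free over
\[
F=\CC[z_1\del_5,\dots,z_4\del_5]\otimes\wedge^\bu(\dd z_1\dd z_4,\dd z_2\dd z_4,\dd z_3\dd z_4).
\]
It is freely generated by its space of \emph{vacua}, the vectors killed by all $\del_a$ and all $\dd z_i\dd z_j$.

The joint kernel of the $\del_a$ on $\fe_n$ is $S=\mathbf 4\oplus\Pi\bar{\mathbf 4}$, where $\mathbf4$ is the representation of $\lie{sl}_4$ on constant vector fields.
This has dimension eight, so $\fe_n$ is irreducible over $\fh$. Its vacuum is $w^n\del_4$.
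It follows that every module $M$ of level $n$ has the form $\fe_n\otimes B$, where $B=\Hom_\fh(\fe_n,M)$ is a super vector space with an action of $\lie{sl}_4$.

\begin{lem}\label{lem:unique}
Let $m,n\geq1$. The bracket $\fe_m\otimes\fe_n\to\fe_{m+n}$ is surjective.
If $M$ has level $m+n$ and is irreducible over $\fh$, then every $\fk$-equivariant map $\fe_m\otimes\fe_n\to M$ factors through the bracket.
\end{lem}

\begin{proof}
The target of the bracket is irreducible, so surjectivity follows from
\begin{equation}\label{eq:vacua}
\big[[z_4\del_5,w^m\del_4],w^n\del_4\big]=-(m+n)\,w^{m+n}\del_4 .
\end{equation}
Write $\fe_m\otimes\fe_n=\fe_{m+n}\otimes B$.
The joint kernel of the $\del_a$ on the left is $\Sym(\bar{\mathbf4})\otimes S\otimes S$, where the first factor consists of polynomials in the relative position.
The Clifford generators act only on $S\otimes S$, which is thus of the form $S\otimes S'$. Comparing characters gives $S'\cong\mathbf4\oplus\bar{\mathbf4}$, up to parity. Hence
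\[
B\cong\Sym(\bar{\mathbf4})\otimes(\mathbf4\oplus\bar{\mathbf4}).
\]
This contains the trivial representation exactly once, in $\bar{\mathbf4}\otimes\mathbf4$.
Now $M$ is the tensor product of $\fe_{m+n}$ with a line. So a map to $M$ is an invariant functional on $B$, and is proportional to the one defined by the bracket.
\end{proof}

\section{The minimal twist of matrix theory}
\label{s:matrix}

In this section we define the spaces $\cH_N$ and the maps that join them. Associativity is proved in Proposition~\ref{prop:assoc}.

\subsection{The space of states}

\parsec
Write $G=GL_N$ and $\fg=\fg_N=\lie{gl}_N$.
The minimal twist of the BFSS model is the reduction to one dimension of holomorphic Chern--Simons theory on $\CC^5$~\cite{ESW,HP}.
Its phase space is $\Pi\fg\otimes\wedge^\bu\CC^4$. The components are a ghost, four matrices $X_a$, the momenta conjugate to these, and six odd matrices $\psi_{ab}=-\psi_{ba}$ which pair among themselves.
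A wave function is a function of the $X_a$ with values in the spinor module of the $\psi_{ab}$, and the ghost imposes $G$-invariance.

We realize spinors as differential forms in three of the matrices.
Let $\cS=\Omega^\bu_{\fg^3}\boxtimes\cO_\fg$, the trivial bundle on $\fg^4$ with fiber $\wedge^\bu(\fg^3)^*$. Parity is form degree modulo two. Set
\[
W=\Tr X_1[X_2,X_3],\qquad D=\dd W\wedge{}+\iota_{X_4},
\]
where $\iota_{X_4}$ is contraction with the vector field $X_i\mapsto[X_4,X_i]$. Since $W$ is invariant, $D^2=0$.

\begin{dfn}
The space of states is $\cH_N=H\big(\Gamma(\fg^4,\cS)^G,D\big)$. We put $\cH_0=\CC$.
\end{dfn}

Besides the rank $N$, we use two gradings, \emph{degree} and \emph{weight}:
\begin{align*}
\deg&=(\text{form degree})+2\,(\text{polynomial degree in }X_4)-2N^2,\\
\wt&=(\text{polynomial degree in }X_1,\dots,X_4)-N^2 .
\end{align*}
The operator $D$ has bidegree $(1,2)$. Each weight space of $\cH_N$ is finite dimensional.

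\parsec
Define matrices of operators $\iota_i$ by letting $\Tr(A\iota_i)$ be contraction with the constant vector $A$ in the $i$th copy of $\fg$. Set $\psi_{i4}=\dd X_i$ and $(\psi_{23},\psi_{31},\psi_{12})=-(\iota_1,\iota_2,\iota_3)$. Then
\[
[\Tr A\psi_{ab},\Tr A'\psi_{cd}]=-\epsilon_{abcd}\Tr AA',
\]
and $D$ is the operator displayed in the introduction.
So the fiber of $\cS$ is the spinor module of the quadratic space $\wedge^2\CC^4\otimes\fg$. The simply connected group $SL_4$ therefore acts on $\cS$, commuting with $G$ and $D$. It preserves parity and weight, though not degree.

This extends to an action of $\fk$ of level $N$ which commutes with $D$. We let $\del_a$ translate $X_a$ by the identity matrix, and we put
\[
z_a\del_5\mapsto\Tr X_a,\qquad\dd z_a\dd z_b\mapsto\sqrt{-1}\,\Tr\psi_{ab}.
\]
Thus $F$ acts by multiplication by $\Tr X_i$, $\Tr\dd X_i$, and $u=\Tr X_4$. We identify $F$ with $\Omega^\bu(\CC^3)[u]$, whose generators have bidegrees $(0,1)$, $(1,0)$, and $(2,1)$ respectively.

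For $N=1$ the differential vanishes and the only vacuum is the even vector $1$. We obtain an isomorphism of $\fk$-modules
\begin{equation}\label{eq:phi1}
\varphi_1\colon\fe_1\to\cH_1,\qquad w\del_4\mapsto1 .
\end{equation}

\parsec
We will need an $\Omega$-deformation as a tool.
Let $K=\CC(\kappa)$ and $(\varepsilon_1,\varepsilon_2,\varepsilon_3)=(-1,\kappa,1-\kappa)$, and put $\delta=\sum_i\varepsilon_i\Tr(X_i\iota_i)$.
Scalars are extended to $K$ whenever $\delta$ appears.
The operator $\delta$ squares to zero. It anticommutes with $D$ because $\sum\varepsilon_i=0$.
Let $t$ be a variable of degree two, and let $\cH^t_N$ be the cohomology of $D+t\delta$ on $K[t]\otimes\Gamma(\fg^4,\cS)^G$.

\subsection{Joining stacks of branes}

\parsec
Let $\lambda=(n_1,\dots,n_l)$ be a composition of $N$. Write $\fg_\lambda$ for the block diagonal matrices and $\fp=\fg_\lambda\oplus\fn$ for the block lower triangular matrices, with groups $G_\lambda$ and $P$. Put $h=\dim\fn$.
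Replacing $\fg$ by $\fg_\lambda$ in the definition of $\cH_N$ gives $\cH_\lambda=\cH_{n_1}\otimes\cdots\otimes\cH_{n_l}$.

Consider the proper map
\[
\pi\colon\widetilde V=G\times_P\fp^4\to\fg^4 .
\]
It has relative dimension $-3h$. Its relative canonical bundle $\omega_\pi$ is associated to the character $\det(\fg/\fp)^{4-1}$ of $P$.
Grothendieck duality~\cite{Har} provides an equivariant trace map $\tr_\pi\colon R\pi_*\omega_\pi[-3h]\to\cO_{\fg^4}$.

Let $\nu\in\wedge^{3h}(\fg^3)^*$ be the product of a basis of the covectors that vanish on $\fp^3$. It transforms under $P$ by $\det(\fg/\fp)^{-3}$. So $\nu\otimes\nu^{-1}$ is an even invariant section of $\pi^*\cS\otimes\omega_\pi[-3h]$, well defined up to a scalar.
The map
\begin{equation}\label{eq:vac}
\wedge^\bu(\fg_\lambda^3)^*\to\wedge^\bu(\fg^3)^*,\qquad s\mapsto s\wedge\nu
\end{equation}
is an isomorphism onto the space of spinors killed by $\Tr(A\psi_{ab})$ for all $A\in\fn$. It commutes with $\Tr(A\psi_{ab})$ for $A\in\fg_\lambda$.
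Over $\fp^4$, it therefore intertwines the operators $D$ and $\delta$ of $\fg_\lambda$ with those of $\fg$.

Pull a $G_\lambda$-invariant section back along $\fp^4\to\fg_\lambda^4$, multiply by $\nu\otimes\nu^{-1}$, and take the trace. This defines
\begin{equation}\label{eq:product}
m_\lambda\colon\cH_\lambda\to\mathbb H\big(\widetilde V,\pi^*\cS\otimes\omega_\pi[-3h]\big)^G\xrightarrow{\ 1\otimes\tr_\pi\ }\cH_N ,
\end{equation}
and likewise $m_\lambda\colon\cH^t_\lambda\to\cH^t_N$.
Here $\cS$ is regarded as a two-periodic complex of vector bundles. Tensoring with it preserves quasi-isomorphisms of bounded complexes, so the second map is well defined. Concretely, it is computed by a zig-zag that applies $D$ a total of $3h$ times.
The scalar in $m_\lambda$ will be fixed in Lemma~\ref{lem:local}.

\begin{lem}\label{lem:formal}
\leavevmode
\begin{enumerate}
\item The map $m_\lambda\colon\cH_\lambda\to\cH_N$ preserves degree and weight, is linear over $\cO(\fg^4)^G$, and commutes with $\delta$ and with $\fk$. Its deformation preserves degree, is linear over $\cO(\fg^4)^G[t]$, and is compatible with reduction modulo $t$.
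\item Suppose $\lambda'$ is obtained from $\lambda$ by subdividing each $n_r$ according to a composition $\lambda^r$. Then $m_\lambda\circ(m_{\lambda^1}\otimes\cdots\otimes m_{\lambda^l})$ is a nonzero constant times $m_{\lambda'}$. The constant is the same for $\cH$ and $\cH^t$.
\end{enumerate}
\end{lem}

\begin{proof}
The form $\nu$ has form degree $3h$, and the generator $\nu^{-1}$ of $\omega_\pi$ has polynomial degree $-h$ in each $X_a$. The zig-zag has bidegree $3h\cdot(1,2)$.
Before the shifts by $N^2$, the degree thus increases by $3h-2h+3h=4h$ and the weight by $-4h+6h=2h$. Since $2h=N^2-\sum n_r^2$, both shifted gradings are preserved.

The second map in \eqref{eq:product} commutes with every invariant $\cO$-linear endomorphism of the complex $\cS$.
The first map commutes with invariant functions, with $\delta$, and with $\Tr\psi_{ab}$, by the properties of \eqref{eq:vac}.
The whole construction is invariant under translation by scalar matrices.

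It remains to treat $SL_4$, which acts on $\widetilde V$ and preserves $\tr_\pi$.
The source of \eqref{eq:vac} is an irreducible Clifford module. So the two properties stated after \eqref{eq:vac} determine that map up to a scalar, and both properties are $SL_4$-invariant.
Since $SL_4$ has no nontrivial characters, the map is equivariant. This proves (1).

For (2), let $P'\subset P$ be the parabolic of $\lambda'$.
The map $G\times_{P'}\fp'^4\to G\times_P\fp^4$ is the base change of the product of the maps $\pi$ for the $\lambda^r$ along the smooth map $[\fp^4/P]\to[\fg_\lambda^4/G_\lambda]$.
Traces commute with flat base change and with composition. The form $\nu$ for $\lambda'$ is, up to a scalar, the product of the forms for $\lambda$ and for the $\lambda^r$. The claim follows.
\end{proof}

\section{Separating the branes}
\label{s:separate}

In this section we compute the product where the eigenvalues of $X_4$ are apart.
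Put $A_N=\cO(\fg)^G$ and $A_\lambda=\cO(\fg_\lambda)^{G_\lambda}$. These rings act on $\cH_N$ and $\cH_\lambda$ through $X_4$, so each class in $\cH_N$ has a support in $\Spec A_N=\Sym^N\CC$.

\begin{dfn}
A class in $\cH_N$, $N\geq1$, is a \emph{bound state} if it is supported on the small diagonal of $\Sym^N\CC$. We write $\cB=\bigoplus_N\cB_N$ for the space of bound states.
\end{dfn}

The main theorem will show that any other $X_a$ gives the same notion. The main result of this section is the following.

\begin{prop}\label{prop:pbw}
The space $\cB$ is closed under supercommutators, and the induced map $U(\cB)\to\cH$ is injective.
\end{prop}

\subsection{Localization}

\parsec
Fix a composition $\mu=(\mu_1,\dots,\mu_k)$ of $N$ and distinct numbers $x_1,\dots,x_k$.
Let $x\in\Spec A_\mu$ be the point at which the $r$th block has the single eigenvalue $x_r$.
The map $\Spec A_\mu\to\Spec A_N$ is \'etale at $x$, so the two rings have the same completion $\widehat A$ there. A subscript $x$ denotes the tensor product with $\widehat A$.
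Let $\mathrm{res}\colon\cH_N\to\cH_\mu$ be the pullback of forms to block diagonal matrices.

Let $\lambda$ be a second composition of $N$. The points $y\in\Spec A_\lambda$ over the image of $x$ are the ways of distributing the eigenvalues among the blocks of $\lambda$.
Call $y$ \emph{unramified} if no $x_r$ occurs in two different blocks.
In that case a permutation matrix conjugates $\fg_\mu$ into $\fg_\lambda$ and carries $x$ to $y$. Let $\mathrm{res}_y\colon\cH_\lambda\to\cH_\mu$ be the corresponding pullback.

Finally, set
\[
\zeta(z)=\frac{(z+t\varepsilon_1)(z+t\varepsilon_2)(z+t\varepsilon_3)}{z},\qquad\zeta_\lambda=\prod\zeta(u_r-u_s).
\]
Here $u_1,\dots,u_N$ are the eigenvalues of $X_4$, and the product is over pairs such that $u_r$ lies in an earlier block of $\lambda$ than $u_s$.

\begin{lem}\label{lem:local}
\leavevmode
\begin{enumerate}
\item The map $\mathrm{res}\colon(\cH_N)_x\to(\cH_\mu)_x$ is an isomorphism.
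\item The scalar in $m_\lambda$ can be chosen so that the following holds for all $\mu$ and $x$. If $v\in\cH^t_\lambda$ vanishes at every ramified point $y$, then
\[
\mathrm{res}\,m_\lambda(v)=\sum_{y\ \mathrm{unramified}}\mathrm{res}_y(\zeta_\lambda v)\qquad\text{in }(\cH^t_\mu)_x .
\]
The same formula, with $t=0$, holds for $v\in\cH_\lambda$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\fs$ be the base change of $\fg_\mu$ to $\widehat A$. Decomposing $X_4$ into generalized eigenspaces identifies the base change of $\fg$ with $G\times_{G_\mu}\fs$.
Since $\widehat A$ is flat over $A_N$, we may compute with $X_4\in\fs$ and take $G_\mu$-invariants.

(1) Let $\mathsf y=(\mathsf y_r)$ be linear coordinates on the off-diagonal part of $\fg^3$, on which $\xi=\ad X_4$ is invertible. Put $\sigma=\sum_r(\xi^{-1}\dd\mathsf y)_r\,\del/\del\mathsf y_r$.
The commutator $[\iota_{X_4},\sigma]$ counts the number of factors $\mathsf y_r$ and $\dd\mathsf y_r$, so it is invertible on the kernel of the surjective cochain map $\mathrm{res}$.
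The commutator $[\dd W,\sigma]$ raises form degree, which is bounded. Hence $[D,\sigma]$ is invertible on the kernel, and the kernel is acyclic.

(2) After base change, $\widetilde V$ is a disjoint union of pieces indexed by the points $y$, and $\tr_\pi$ is the sum of their traces.
The first map in \eqref{eq:product} is $A_\lambda$-linear, so the ramified pieces contribute nothing.

Fix an unramified $y$. After conjugation we may assume that $\fg_\mu\subset\fg_\lambda$ and that $x$ maps to $y$.
Up to a constant, the Jacobian of $G\times_P\fp\to\fg$ is $J=\det(\ad X_4|\fg/\fp)$, which is invertible on $\fs$. Moreover, $X_4\in\fs$ preserves exactly one flag of type $y$.
So the piece indexed by $y$ is the closed subscheme $\fp^3\times\fs\subset\fg^3\times\fs$, and it contributes $J^{-1}$ times the trace for this embedding.

Let $Y=(\fn^-)^3$, where $\fn^-$ is the nilradical opposite to $\fn$. We first restrict to $\fg_\lambda^3\times Y$.
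This is transverse to $\fp^3$, so the trace restricts to the trace for the embedding $\{0\}\subset Y$. On this subspace $W$ does not depend on $Y$.

Now let $\mathsf y_r$ be coordinates on $Y$, and let $\xi$ act on its $i$th summand by $\ad X_4+t\varepsilon_i$.
Resolve the origin by the Koszul complex $\cO_Y\otimes\wedge^\bu(\eta_r)$ with differential $\sum\mathsf y_r\eta_r$. The trace is then the projection to the term free of $\eta$.
The Mathai--Quillen form~\cite{MQ}
\[
\Theta=\det(\xi)\exp\Big(-\sum_r(\xi^{-1}\dd\mathsf y)_r\,\eta_r\Big)
\]
is even, is polynomial in $\xi$, and is killed by $\iota_\xi+\sum\mathsf y_r\eta_r$.
Its top term in $\eta$ is a nonzero constant times $\nu\prod\eta_r$. So $v\,\Theta$ is a cocycle lifting a constant multiple of $v\wedge\nu\otimes\nu^{-1}$, and its trace is $\det(\xi)\,v$.

The contribution of $y$ is therefore $\mathrm{res}_y(J^{-1}\det(\xi)v)=\mathrm{res}_y(\zeta_\lambda v)$, up to a nonzero constant that depends only on $\lambda$. We rescale $m_\lambda$ to remove it.
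\end{proof}

\parsec
Let $\Sh=\bigoplus_NK[t][u_1,\dots,u_N]^{S_N}$ be the shuffle algebra. The product of $f\in\Sh_m$ and $g\in\Sh_n$ is the sum of $\zeta_{(m,n)}\cdot(f\otimes g)$ over all $(m,n)$-shuffles of the variables. It is associative.
Pulling forms back to $X_1=X_2=X_3=0$ defines a map $\rho\colon\cH^t\to\Sh$.

\begin{prop}\label{prop:assoc}
The maps $m_{(m,n)}$ make $\cH$ and $\cH^t$ into associative superalgebras, in which $m_\lambda$ is the iterated product. The map $\rho$ is a homomorphism.
\end{prop}

\begin{proof}
For $\mu=(1,\dots,1)$ every $y$ is unramified. So Lemma~\ref{lem:local} says that $\rho$ takes $m_\lambda$ to the iterated shuffle product.
All shuffle powers of $1\in\Sh_1$ are nonzero, since at $t=0$ they equal $N!\prod_{r<s}(u_r-u_s)^2$.
Evaluating on products of copies of $1\in\cH^t_1$ and applying $\rho$, we see that the constants in Lemma~\ref{lem:formal}(2) equal one.
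\end{proof}

By Lemma~\ref{lem:formal}, both $\fk$ and $\delta$ act on $\cH$ by derivations.

\subsection{The Lie algebra of bound states}

\begin{proof}[Proof of Proposition~\ref{prop:pbw}]
Let $v_1,\dots,v_l$ be homogeneous bound states of ranks $n_1,\dots,n_l$, and take $\mu$ and $x$ as above with $k\geq l$.
At a point in the support of $v_1\otimes\cdots\otimes v_l$, each block has a single eigenvalue. If $l<k$, no such point lies over $x$. If $l=k$, every such point over $x$ is unramified.
At $t=0$ we have $\zeta(z)=z^2$, so $\zeta_\lambda$ does not depend on the order of the blocks. Lemma~\ref{lem:local} gives, in $(\cH_\mu)_x$,
\begin{equation}\label{eq:sep}
\mathrm{res}(v_1\cdots v_l)=
\begin{cases}
0,&l<k,\\
\zeta_\mu\sum_\tau\pm\,v_{\tau(1)}\otimes\cdots\otimes v_{\tau(k)},&l=k.
\end{cases}
\end{equation}
The sum is over permutations with $n_{\tau(r)}=\mu_r$ for all $r$, the sign is the Koszul sign, and $\zeta_\mu$ is a unit.

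The support of $[v_1,v_2]$ consists of cycles $n_1[x_1]+n_2[x_2]$.
If $x_1\neq x_2$, then $\mathrm{res}[v_1,v_2]$ vanishes at this point, because \eqref{eq:sep} is supersymmetric in the $v_r$.
By Lemma~\ref{lem:local}(1), the point is not in the support. So $[v_1,v_2]$ is a bound state.

Each $\cB_n$ is stable under $\Tr X_4$ and under the locally nilpotent operator $\del_4$. It is therefore free over $\CC[\Tr X_4]$.
Consequently the support of a nonzero element of $\cB_{\mu_1}\otimes\cdots\otimes\cB_{\mu_k}$ is the whole product $\CC^k$ of small diagonals, and the element remains nonzero in $(\cH_\mu)_x$.

Now expand a nonzero element of $U(\cB)$ of rank $N\geq1$ in a Poincar\'e--Birkhoff--Witt basis. Let $k$ be the greatest length of a monomial that occurs, and let $\mu$ list the ranks of the factors in one such monomial.
By \eqref{eq:sep}, the image of our element in $(\cH_\mu)_x$ is $\zeta_\mu$ times the symmetrization of its component of type $\mu$. This is nonzero.
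\end{proof}

\section{Counting states}
\label{s:count}

In this section we determine the size of $\cH$. The product plays no role.

\begin{prop}\label{prop:count}
There are integers $s_n$ and an isomorphism of vector spaces
\[
\cH\cong\Sym\Big(\bigoplus_{n\geq1}F\cdot\mathsf v_n\Big)
\]
which respects rank, degree, and weight. Here $\mathsf v_n$ is an even symbol of rank $n$, degree $-2$, and weight $s_n$, and $\Sym$ is the free supercommutative algebra.
\end{prop}

We will find in \S\ref{s:proof} that $s_n=-1$ for all $n$.

\subsection{A functor on Hodge modules}

\parsec
We use Saito's polarizable pure Hodge modules~\cite{Sai1,Sai2}, regarded as filtered right $\mathcal D$-modules.
Let $Y$ be a smooth variety with a function $f$. For a Hodge module $\cM$ on $Y$, the associated graded $\gr\cM$ is a coherent sheaf on $T^*Y$. We restrict it to the graph of $\dd f$ and put
\[
\Phi_f(\cM)=R\Gamma\big(Y,L(\dd f)^*\gr\cM\big).
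\]
This has the following properties.
\begin{enumerate}
\item[(a)] For the constant Hodge module $\QQ_Y[\dim Y]$, the sheaf $\gr\cM$ is $\omega_Y$ on the zero section. Its Koszul resolution gives $\Phi_f=R\Gamma(Y,(\Omega^\bu_Y,\dd f\wedge))[\dim Y]$.
\item[(b)] If $g\colon Y'\to Y$ is projective on the support of $\cM$, then
\[
H^j\Phi_{f\circ g}(\cM)\cong\bigoplus_rH^{j-r}\Phi_f({}^pH^rg_*\cM).
\]
Indeed, the associated graded of the filtered direct image is obtained by pulling back and pushing forward along $T^*Y'\leftarrow Y'\times_YT^*Y\to T^*Y$~\cite{Lau}. Restricting to the graph of $\dd f$ gives the left side.
By Saito's theorem, the filtered direct image is strict and is the direct sum of its cohomology modules \cite[5.3.1]{Sai1}, \cite[\S4.5]{Sai2}. So there is a canonical spectral sequence from the right side to the left, and it degenerates. If $g$ is finite on the support, there is only one term and the isomorphism is canonical.
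\item[(c)] For a sum of functions on a product, $\Phi$ takes external products to tensor products. This is compatible with permutations of the factors, which act on Hodge modules as in~\cite{MSS}.
\end{enumerate}

All our modules will be equivariant for an action of $\CC^\times$ under which $f$ has weight three.
Let $p$ denote minus the filtration index, so that $\Omega^p_Y$ in (a) has index $p$ and a Tate twist $(r)$ lowers $p$ by $r$.
The graph of $\dd f$ is homogeneous for the grading
\[
\varpi=(\CC^\times\text{-weight})-3p ,
\]
so $\Phi_f$ is graded by $\varpi$. The identifications (a) and (c) and the spectral sequence in (b) respect this grading.
The $\CC^\times$-weight is given by the action of the Euler vector field, so every isomorphism of such Hodge modules respects it as well.

\begin{lem}\label{lem:micro}
Let $Y$ be an affine space with a linear action of $\CC^\times$, and let $f$ and $\cM$ be as above. Suppose that the perverse sheaf of vanishing cycles $\phi_f\cM$ is a skyscraper of rank one at the origin. Then $\Phi_f(\cM)$ is one dimensional and lies in degree zero.
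\end{lem}

\begin{proof}
Let $\Lambda$ be the characteristic cycle of $\cM$ and let $\Gamma$ be the graph of $\dd f$.
The symbol of the Euler field vanishes on $\Lambda$ and equals $3f$ on $\Gamma$. So $\Lambda\cap\Gamma$ lies over $f^{-1}(0)$.

We use two facts about a perverse sheaf with field coefficients. First, the part of $\Lambda\cap\Gamma$ over $f^{-1}(0)$ projects onto the support of the vanishing cycles \cite[Proposition 2.6]{Mas}.
Second, at an isolated point the intersection multiplicity equals the dimension of the stalk of the vanishing cycles. This is the index theorem of L\^e, Sabbah, and Ginsburg \cite[Theorem 2.1]{Mas}.
Hence $\Lambda$ meets $\Gamma$ in a single point, with multiplicity one.

The sheaf $\gr\cM$ is Cohen--Macaulay of dimension $\dim Y$ \cite[5.1.13]{Sai1}.
The $\dim Y$ equations of $\Gamma$ therefore form a regular sequence on it, and the length of the quotient is the intersection multiplicity.
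\end{proof}

\subsection{Triples of matrices}

\parsec
Let $M_n=\fg_n^3/\!\!/GL_n$, a variety of dimension $2n^2+1$, and let $\IC_n$ be its intersection cohomology Hodge module. We have $M_n\cong\CC^3\times M_n^0$, where $M_n^0$ is defined by traceless matrices.

Let $\Aff$ be the affine space with one coordinate for each nonempty cyclic word of length at most $\ell$ in three letters.
For $\ell$ large, traces of words embed $M_1,\dots,M_N$ as closed subvarieties of $\Aff$.
The direct sum of matrices is then the restriction of addition in $\Aff$, and $W$ is the restriction of a linear function. We let $\CC^\times$ scale the three matrices and write $\Phi=\Phi_W$. By (b), enlarging $\ell$ changes nothing.

Let $Y_{N,k}$ be the quotient by $G$ of the set of pairs $(X,v)\in\fg^3\times\Hom(\CC^k,\CC^N)$ such that the image of $v$ generates $\CC^N$ under the $X_i$.
The action on this set is free. The variety $Y_{N,k}$ is smooth, and the map $g_k\colon Y_{N,k}\to M_N$ is projective.

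\begin{lem}\label{lem:framed}
Fix $j$. For $k$ large, $\mathbb H^j(Y_{N,k},(\Omega^\bu,\dd W\wedge))$ is the part of $\cH_N$ of degree $j-2N^2$. Under this identification, $\varpi+3N^2=\wt-2\deg$.
\end{lem}

\begin{proof}
Put $Z=\fg^3\times\Hom(\CC^k,\CC^N)$, and let $q\colon Z^\circ\to Y=Y_{N,k}$ be the principal $G$-bundle above.
The sequence $0\to q^*\Omega^1_Y\to\Omega^1_{Z^\circ}\to\fg^*\otimes\cO\to0$ is exact. Hence the Koszul complex
\[
\Omega^p_{Z^\circ}\to\Omega^{p-1}_{Z^\circ}\otimes\fg^*\to\cdots\to\cO\otimes\Sym^p\fg^*,
\]
whose differential is $\iota_{X_4}$, resolves $q^*\Omega^p_Y$.
Filtering by $p$, we see that the hypercohomology in the lemma is that of $(\Omega^\bu_{Z^\circ}\otimes\cO(\fg),\dd W+\iota_{X_4})$, after taking $G$-invariants.

The complement of $Z^\circ$ in $Z$ has codimension at least $k-N+1$. So for $k$ large we may replace $Z^\circ$ by the affine space $Z$.
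The center of $G$ acts trivially on $\fg$ and scales $v$, so invariant forms involve neither $v$ nor $\dd v$. What remains is the complex defining $\cH_N$.
On $X_i$, $\dd X_i$, and $X_4$, the grading $\varpi$ takes the values $1$, $-2$, and $-3$. This gives the last claim.
\end{proof}

\parsec
We quote two results from Donaldson--Thomas theory.
For fixed $r$, the Hodge module ${}^pH^rg_{k*}\QQ$ is independent of $k$ for $k$ large. Using these stable values, set
\[
\cK_N=\bigoplus_r{}^pH^r(g_{k*}\QQ)(N^2)[2N^2-r].
\]

\begin{thm}[{\cite{MR}; \cite[Theorem A]{DM} with zero potential}]\label{thm:int}
There is an isomorphism of cohomologically graded Hodge modules
\[
\bigoplus_{N\geq0}\cK_N\cong\Sym\Big(\bigoplus_{n\geq1,\,r\geq0}\IC_n(n^2-r)[-1-2r]\Big).
\]
The symmetric algebra is formed using the external product followed by direct image along the finite maps $M_m\times M_n\to M_{m+n}$.
\end{thm}

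\begin{thm}[{\cite[\S5]{Dav1}; see also \cite[\S5]{Dav2}}]\label{thm:bps}
The perverse sheaf $\phi_W\IC_n$ is the constant perverse sheaf of rank one on the locus $\CC^3\subset M_n$ of scalar triples.
\end{thm}

\begin{proof}[Proof of Proposition~\ref{prop:count}]
The isomorphism $\CC^3\times M_n^0\to M_n$ extends to a map $\CC^3\times\Aff\to\Aff$, by substituting $X_i+x_i$ in each word and setting $\Tr1=n$. The pullback of $W$ is $W$ on the second factor.
So (a), (b), and (c) give
\[
\Phi(\IC_n)=\Omega^\bu(\CC^3)[3]\otimes\Phi(\IC_{M_n^0}).
\]
By Theorem~\ref{thm:bps} and Lemma~\ref{lem:micro}, the last factor is a line in degree zero.
The operation $(-r)[-2r]$ changes degree and $\varpi$ exactly as multiplication by $u^r$ does. Hence
\[
H^\bu\Phi\Big(\bigoplus_{r\geq0}\IC_n(n^2-r)[-1-2r]\Big)\cong\Omega^\bu(\CC^3)[u]\cdot\mathsf v_n=F\cdot\mathsf v_n ,
\]
where $\mathsf v_n$ has degree $-2$ and is homogeneous for $\varpi$.

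On the other hand, $H^\bu\Phi(\cK_N)\cong\cH_N$ by Lemma~\ref{lem:framed}, (a), and (b), and here $\varpi$ corresponds to $\wt-2\deg$.
The passage to large $k$ is harmless, because $\Phi$ sends a Hodge module to a complex in degrees $[-\dim\Aff,0]$.
By (b) and (c), $H^\bu\Phi$ commutes with $\Sym$. Applying it to Theorem~\ref{thm:int} completes the proof.
\end{proof}

\section{The interactions}
\label{s:proof}

In this section we prove the main theorem. What is left is to show that every bound state can be assembled from single branes.

Let $\fb\subset\cB$ be the super Lie algebra generated by $\cH_1$. Each $\fb_n=[\fb_1,\fb_{n-1}]$ is a bigraded $\fk$-submodule of $\cH_n$. Define
\[
e_k=u^k\in\cH_1,\qquad b_1=e_0,\qquad b_n=[e_1,b_{n-1}]\in\fb_n .
\]
Since $e_0$ has bidegree $(-2,-1)$ and $e_1$ has bidegree $(0,0)$, every $b_n$ has bidegree $(-2,-1)$.
The same formulas define classes $b_n^t\in\cH^t_n$.

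\subsection{Commutators do not vanish}

We use the Fock representation of the shuffle algebra, due to Schiffmann and Vasserot.

\begin{thm}[{\cite[Corollary 6.4 and (1.35)]{SV}; see \cite[\S2.2 and \S4.6]{AS}}]\label{thm:fock}
At $t=1$, the subalgebra of $\Sh$ generated by $\Sh_1$ acts on $K[p_1,p_2,\dots]$. The element $(\ad u_1)^{n-1}(1)$, formed from $u_1,1\in\Sh_1$, acts as multiplication by a nonzero multiple of~$p_n$.
\end{thm}

\begin{lem}\label{lem:nonzero}
Let $N\geq2$. Suppose that $\fb_n$ is a free $F$-module on $b_n$ for all $n<N$, and that $U(\fb)$ contains every class in $\cH_N$ of degree less than $-2$. Then $\fb_N\neq0$.
\end{lem}

\begin{proof}
Suppose that $\fb_N=0$, so that $\fb=\bigoplus_{n<N}F\cdot b_n$.
The derivation $\delta$ kills the $e_k$, and hence the $b_n$. It commutes with $\Tr X_a$, and $[\delta,\Tr\dd X_i]=\varepsilon_i\Tr X_i$.
So it acts on $F\cdot b_n$ as a Koszul differential.
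The Lie algebra $\fw=H(\fb,\delta)$ therefore has a basis of even classes $u^kb_n$ of degree $2k-2$, with $k\geq0$ and $n<N$. Here $u=\Tr X_4$ as before.
By the Poincar\'e--Birkhoff--Witt theorem, $H(U(\fb),\delta)=U(\fw)$.

Let $\mathcal A\subset\cH^t$ be the $K[t]$-subalgebra generated by the $e_k$.
Multiplication by $\Tr X_4$ is a derivation of $\cH^t$ sending $e_k$ to $e_{k+1}$, so $u^kb^t_n\in\mathcal A$.
Let $I\subset\cH^t_N$ be the sum of the $t$-torsion submodule and $\sum_{n<N}b_n^t\,\mathcal A_{N-n}$. We claim that
\begin{equation}\label{eq:claim}
\text{every }v\in\cH^t_N\text{ of degree less than }-2\text{ lies in }I.
\end{equation}

We need three properties of the reduction map $\cH^t_N\to\cH_N$. Its kernel is $t\cH_N^t$. Its image consists of $\delta$-closed classes. Every $\delta$-exact class is the reduction of a torsion class: if $Ds=0$, then $\delta s$ is a cocycle for $D+t\delta$, and $t\delta s=(D+t\delta)s$.

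We prove \eqref{eq:claim} by induction on the degree, which is bounded below.
The reduction of $v$ lies in $U(\fb)$ and is $\delta$-closed. So it is the sum of a $\delta$-exact class and a combination of ordered monomials in the $u^kb_n$.
Choose the order so that the factors with $k=0$ come first. A monomial of negative degree must contain such a factor. It therefore begins with some $b_n$, and lifts to $b^t_n\mathcal A_{N-n}$.
Thus $v\in I+tv'$ for some $v'$ of smaller degree, and \eqref{eq:claim} follows.

Since $b_N=0$, we have $b_N^t=tv$ with $v$ of degree $-4$. Hence $b_N^t\in I$.
Apply $\rho$, which kills torsion, set $t=1$, and act on $1\in K[p_1,p_2,\dots]$.
By Theorem~\ref{thm:fock}, $p_N$ lies in the ideal $(p_1,\dots,p_{N-1})$. This is a contradiction.
\end{proof}

\subsection{Identification with $E(5,10)$}

\begin{proof}[Proof of the Main Theorem]
We prove the following statements by induction on $N$.
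\begin{enumerate}
\item For $n\leq N$ there are isomorphisms of $\fk$-modules $\varphi_n\colon\fe_n\to\fb_n$, extending \eqref{eq:phi1}, which preserve all brackets of total rank at most $N$.
\item For $n\leq N$, the module $\fb_n$ is free over $F$ on $b_n$, and $s_n=-1$.
\item $U(\fb)$ and $\cH$ agree in ranks at most $N$.
\end{enumerate}
The case $N=1$ is clear. Assume the statements for $N-1$.

Let $\cH'_N\subset\cH_N$ be the image under symmetrization of the rank $N$ part of $\Sym(\bigoplus_{n<N}\fb_n)$. It is a bigraded $\fk$-submodule.
By Proposition~\ref{prop:pbw}, symmetrization is injective and $\fb_N\cap\cH'_N=0$.
By Proposition~\ref{prop:count} and the inductive hypothesis, the quotient $C=\cH_N/\cH'_N$ has the same bigraded dimension as $F\cdot\mathsf v_N$.
As a module of level $N$, it is free over $F$ on its vacua. So its space of vacua is a line, and $C$ is irreducible over $\fh$.

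The module $C$ vanishes in degrees less than $-2$. Lemma~\ref{lem:nonzero} therefore applies, and $\fb_N\neq0$.
The injection $\fb_N\to C$ is then an isomorphism, which proves (3).

The commutator defines a surjective $\fk$-equivariant map
\[
\fe_1\otimes\fe_{N-1}\to\fb_N,\qquad v\otimes v'\mapsto[\varphi_1v,\varphi_{N-1}v'].
\]
By Lemma~\ref{lem:unique}, it is the bracket followed by a map $\varphi_N\colon\fe_N\to\fb_N$. This map is an isomorphism, since both sides are irreducible.
Thus brackets of $\fe_1$ with $\fe_{N-1}$ are preserved. Since $\fe_m=[\fe_1,\fe_{m-1}]$, the Jacobi identity and induction on $m$ show that brackets of $\fe_m$ with $\fe_{N-m}$ are preserved. This proves (1).

We have $e_1=\varphi_1[z_4\del_5,w\del_4]$. So \eqref{eq:vacua} gives
\[
b_N=(-1)^{N-1}N!\;\varphi_N(w^N\del_4).
\]
Hence $b_N$ is the vacuum of $\fb_N\cong C$, and $s_N=\wt b_N=-1$. This proves (2) and completes the induction.

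We have shown that $\fe_+\cong\fb$ and that $U(\fb)\to\cH$ is surjective. By Proposition~\ref{prop:pbw}, the maps $U(\fb)\to U(\cB)\to\cH$ are injective.
So both are isomorphisms, and $\fb=\cB$.
\end{proof}

\section{Consequences}
\label{s:consequences}

\subsection{The threshold bound state}

Removing the center of mass gives $\cH_N=F\otimes\cH_N^0$, where $\cH_N^0$ is the space of states of the $SU(N)$ model, defined with traceless matrices.

\begin{cor}
For every $N$, the classes in $\cH^0_N$ supported at the origin of $\lie{sl}_N^4/\!\!/G$ form a line. It is $SL_4$-invariant, and is represented by a wave function of polynomial degree $N^2-1$.
\end{cor}

\begin{proof}
Such a class is a vacuum of $\cB_N=F\cdot b_N$, so it is a multiple of $b_N$.
Conversely, the invariant functions on $\lie{sl}_N^4$ preserve $\cB_N\cap\cH^0_N=\CC b_N$. Those of positive degree raise the weight, so they kill $b_N$.
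The group $SL_4$ preserves this line in $\cH^0_N$, and so acts trivially on it. The polynomial degree is $N^2+\wt b_N$.
\end{proof}

\subsection{The character}

Let $t_1,\dots,t_4$, with product one, be the weights of the torus of $SL_4$ on $z_1,\dots,z_4$. Let $q$ record the grading $\wt$, and put $q_a=qt_a$. Write $\mathrm{PE}$ for the plethystic exponential.

\begin{cor}
The supercharacters of the spaces $\cH_N$ are given by
\[
\sum_{N\geq0}y^N\operatorname{sch}\cH_N=\mathrm{PE}\left[\frac{y}{1-y}\cdot\frac{\sum_aq_a^{-1}-q^{-2}\sum_aq_a}{\prod_a(1-q_a)}\right].
\]
\end{cor}

\begin{proof}
Each $\fe_n$ is $\CC[z_1,\dots,z_4]\otimes(\mathbf4\oplus\Pi\bar{\mathbf4})$, with the second factor in weight $-1$. Apply the main theorem and the Poincar\'e--Birkhoff--Witt theorem.
\end{proof}

The supercharge has weight two, so the dependence on $q$ is not visible to an index.
At $q=1$ the second fraction is, up to sign, the residue at $q_5=1$ of the single particle index of \cite[\S1.5]{RSW}.

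\subsection{The fifth direction}

The matrix model has a manifest $SL_4$ symmetry. The last corollary shows that its bound states already carry the local symmetries of the fivefold, including $\lie{sl}_5$.

\begin{cor}
The action of $\fk$ on $\cH$ extends to an action of the infinite-dimensional algebra $\fe_0$ by derivations.
Moreover, the Lie algebra $\cB$ of bound states embeds as a dense subalgebra of the linearly compact simple super Lie algebra $E(5,10)$.
\end{cor}

\begin{proof}
The first statement holds because $\fe_0$ normalizes $\fe_+$.
For the second, expand elements of $\fe_+$ in Taylor series at $z=0$, $w=1$. This is an injective homomorphism to $E(5,10)$.
Using $\Omega$, identify divergence-free vector fields with closed four-forms. Every element of $E(5,10)$ is then the differential of a formal form.
The space $w\,\CC[z_1,\dots,z_4,w]$ is dense in $\CC[[z_1,\dots,z_5]]$, and differentials of one-forms and three-forms with coefficients in this space lie in $\fe_+$. So the image is dense.
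\end{proof}

\end{document}
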